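\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\mq}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Foliated pluricanonical forms and invariance of the volume]{Extension of foliated pluricanonical forms and deformation invariance of the volume of foliations}
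\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic extension theorem of Ohsawa--Takegoshi type for pluricanonical forms of holomorphic foliations, from invariant subvarieties with arbitrary normal bundle. As applications, we show that the volume of a foliation with canonical singularities is a deformation invariant in projective families, in every dimension and every rank, and we prove an asymptotic positivity theorem for direct images of foliated pluricanonical bundles. The proof uses Wronskians along the leaves and needs no resolution of singularities of foliations.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
This paper proves an extension theorem for pluricanonical forms of holomorphic foliations. From it we deduce a foliated version of Siu's invariance of plurigenera, at the level of volumes, and a foliated version of the positivity of direct images. Our starting points are the work of Deng, Wang, Zhang and Zhou \cite{DWZZ} and the inductive method of Siu \cite{Siu98} and P\u{a}un \cite{Pau07}.

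Let us first recall the case of a fibration $p:X\to Y$. The Ohsawa--Takegoshi theorem \cite{OT87} extends twisted canonical forms from a fiber, and it has two major consequences. One is the positivity of $K_{X/Y}$ and of its direct images \cite{BP08,DWZZ}. The other is the invariance of plurigenera \cite{Siu98,Siu02,Kaw99,Nak04,Pau07}, recently established for K\"ahler families \cite{LPWZ26,LW26,HL26}. A lesson of \cite{DWZZ} is that positivity does not require a sharp extension theorem. It is enough to extend high tensor powers with a loss that disappears in the limit.

The relative canonical bundle of a submersion is the canonical bundle of the foliation by its fibers. It is therefore natural to ask whether these results hold for the canonical bundle $K_\F$ of an arbitrary foliation $\F$. The usual tools are missing. The leaves need not be closed, no analogue of Kodaira vanishing is available for $K_\F$, and the canonical ring need not be finitely generated \cite{McQ08}. On surfaces, Brunella \cite{Bru01} proved that the Kodaira dimension of a foliation with reduced singularities is a deformation invariant. Cascini and Floris \cite{CF18} proved that its plurigenera $h^0(mK_\F)$ are invariant for large $m$, and showed that this fails for small $m$. Their arguments use the birational theory of foliated surfaces. We know of no corresponding result for general foliations in higher dimension.

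We show that an asymptotic extension theorem holds in all dimensions and ranks. For a $\mq$-line bundle $L$ on $X$ and a subvariety $Z$ of dimension $n$, the restricted volume \cite{ELMNP} is
$$\vol_{X|Z}(L)=\limsup_{m}\frac{n!}{m^n}\dim\operatorname{Im}\big(H^0(X,mL)\to H^0(Z,mL)\big).$$
The notions concerning foliations are recalled in \S\ref{sec:fol}.

\begin{thm}\label{thm-intr:ext}
Let $X$ be a normal complex projective variety and $\F$ a foliation on $X$ such that $K_\F$ is $\mq$-Cartier. Let $Z\subset X$ be a normal invariant subvariety, not contained in $\Sing\F$, such that the induced foliation $\F_Z$ has canonical singularities. Then for every ample $\mq$-line bundle $A$ on $X$,
$$\vol_{X|Z}(K_\F+A)\geq \vol(K_{\F_Z}+A|_Z).$$
If $Z\cap\Sing\F$ has codimension at least two in $Z$, then $K_\F|_Z=K_{\F_Z}$ and equality holds.
\end{thm}

\begin{rem}
The bundle $A$ may be arbitrarily small, and nothing is assumed about the normal bundle of $Z$. In particular, if $K_{\F_Z}$ is pseudoeffective, then so is $K_\F$. When $Z$ is a smooth fiber of a fibration, this recovers the pseudoeffectivity of $K_{X/Y}$. For earlier positivity theorems on $K_\F$, see \cite{Bru03,CP19}.
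\end{rem}

The proof rests on three observations. As in Siu's method, we begin with the ample bundle $A$, whose high powers extend, and add $K_\F$ a little at a time.

The first observation is that the $L^2$ estimate in this induction can be replaced by differentiation. Let $\F$ have rank $r$, and put $\rho=\binom{N+r}{r}$. The Wronskian of order $N$ along the leaves turns $\rho$ sections of $kL$ into a section of
$$\rho\Big(kL+\frac{N}{r+1}K_\F\Big).$$
It commutes with restriction to invariant subvarieties. If $N$ is proportional to $k$, it carries us from $L$ to $L+\sigma K_\F$ for a definite $\sigma>0$. Wronskians are classical; for a recent use as a source of global sections, see \cite{Bro17}.

These Wronskians vanish along the singular set of $\F_Z$, and no blow-up need remove that set. The second observation is that the resulting loss can be made small. After $J$ successive Nash blow-ups of a canonical foliation, each followed by a resolution of the ambient variety, the loss is at most $1/J$ times the ordinary relative canonical divisor (Lemma \ref{lem:nash}).

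The third observation is that $Z$ is the closure of a leaf of an auxiliary foliation on $X$. Wronskians along this second foliation gain exactly the relative canonical divisor. Using them with weight $1/J$ cancels the loss, at a cost which tends to zero with $1/J$.

We now turn to the applications. By a \emph{family of foliations} we mean the following data. The map $p:X\to Y$ is a flat projective morphism onto a connected complex manifold, with normal irreducible fibers $X_t$ of dimension $n$, and $X$ carries a $p$-ample line bundle. The foliation $\F$ on $X$ is tangent to the fibers, $K_\F$ is $\mq$-Cartier, and $\Sing\F$ meets every fiber in codimension at least two. Each fiber then carries a foliation $\F_t$ with $K_{\F_t}=K_\F|_{X_t}$. We fix a point $0\in Y$.

\begin{thm}\label{thm-intr:inv}
Consider a family of foliations such that $\F_0$ has canonical singularities. Let $A$ be a $p$-ample $\mq$-line bundle, or $A=0$. Then
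$$\vol(K_{\F_t}+A|_{X_t})\geq\vol(K_{\F_0}+A|_{X_0})\qquad\text{for all } t\in Y.$$
Equality holds for very general $t$, and for every $t$ such that $\F_t$ has canonical singularities.
\end{thm}

Thus, for foliations with canonical singularities, being of general type and having pseudoeffective canonical class are deformation invariant properties. When $p$ is smooth, the Ohsawa--Takegoshi theorem turns the asymptotic statement into an exact one, with a twist that does not depend on the degree.

\begin{thm}\label{thm-intr:twist}
Consider a family of foliations such that $p$ is a submersion and $\F_0$ has canonical singularities. Let $A$ be a $p$-ample line bundle. For all $m\geq1$ and all
$$u\in H^0(X_0,mK_{\F_0}+A),\qquad h\in H^0(X_0,K_{X_0}+A),$$
the product $uh$ extends to a section of $K_{X/Y}+mK_\F+2A$ near $X_0$.

If $\F_t$ also has canonical singularities, then $K_{\F_t}$ and $K_{\F_0}$ have the same numerical dimension $\kappa_\sigma$, and
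$$h^0(X_t,mK_{\F_t})-h^0(X_0,mK_{\F_0})=O(m^{n-1}).$$
\end{thm}

For degenerations we prove that the volume of a nearby fiber is at least the sum of the volumes of the reduced components of the special fiber (Theorem \ref{thm:degen}). This is a foliated analogue of inequalities of Nakayama and Takayama \cite{Nak04,Tak07}.

The last application concerns direct images. It says that $p_*(mK_\F)$ is asymptotically weakly positive.

\begin{thm}\label{thm-intr:direct}
Let $p:X\to Y$ be a surjective morphism with connected fibers between smooth projective varieties, and let $\F$ be a foliation tangent to the fibers. Suppose that, for one regular value $y$, the set $X_y\cap\Sing\F$ has codimension at least two in $X_y$, the foliation $\F_y$ has canonical singularities, and $K_{\F_y}$ is big. Let $H$ be an ample $\mq$-line bundle on $Y$ and let $\epsilon>0$. Then, for all sufficiently divisible $m$, the global sections of $p_*(mK_\F)\otimes\cO_Y(mH)$ generate a subsheaf of rank at least $(1-\epsilon)\rk p_*(mK_\F)$.
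\end{thm}

\begin{rem}\label{rem:weights}
We prove the extension theorem for weighted sums $\sum c_jK_{\F_j}$, assuming only that the weighted sum of the discrepancies is nonnegative. Theorem \ref{thm-intr:inv} holds for such sums with the same proof. It therefore covers the adjoint classes $cK_\F+(1-c)K_{X/Y}$ studied in \cite{SS23,CHL24}.
\end{rem}

\begin{rem}
For $\F=T_{X/Y}$ the statements above are known, in stronger forms. For general foliations our results are asymptotic, and the examples of \cite{CF18} show that equality of all plurigenera is false. We do not decide whether the plurigenera agree for large $m$ in dimension at least three, and we do not treat non-projective K\"ahler families.
\end{rem}

\section{Foliations and invariant subvarieties}\label{sec:fol}
In this section we fix the notation. We also introduce the functions that measure the vanishing of forms along the leaves.

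\subsection{The setting}\label{subsec:setting}
In \S\S\ref{sec:fol}--\ref{sec:ext}, $X$ is a normal irreducible complex space and $p:X\to Y$ is a projective morphism to a complex manifold. We fix $0\in Y$ and a normal irreducible subvariety $Z\subset p^{-1}(0)$ of dimension $n\geq1$ which is not contained in $\Sing X$. The manifold $Y$ may be a point; this is the case of Theorem \ref{thm-intr:ext}.

We work near $p^{-1}(0)$. Sections on $X$ are germs along this fiber, and ample means $p$-ample. Line bundles are written additively. A statement holds for \emph{sufficiently divisible} $k$ if it holds for all positive multiples of some positive integer. For a line bundle $\cL$ on $X$, put
$$V(\cL)=\operatorname{Im}\big(H^0(X,\cL)\to H^0(Z,\cL)\big).$$
Then $V(\cL)\cdot V(\cL')\subset V(\cL+\cL')$. If $A$ is an ample line bundle, Serre's theorems give
\begin{equation}\label{eq:serre}
V(\cL+jA)=H^0(Z,\cL+jA)\qquad\text{for } j\gg0.
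\end{equation}

A \emph{model} is a birational morphism $\mu:S\to Z$ from a smooth projective variety. Since $Z$ is normal, $H^0(S,\mu^*\cL)=H^0(Z,\cL)$. Let $\Val$ be the set of valuations $v=\operatorname{ord}_\Gamma$ of $\mc(Z)$, where $\Gamma$ is a prime divisor on some model. A $\mq$-divisor $E$ on a model defines a function $v\mapsto v(E)$ on $\Val$, which does not change when $E$ is pulled back. We identify $E$ with this function. Two divisors on the same model satisfy $E\leq E'$ if and only if the functions do.

We write $\ell_S(v)\geq1$ for the log discrepancy of $v$ with respect to a model $S$. If $\Theta$ is an effective divisor on a model $S'$ dominating $S$, there is a constant $C$ such that
\begin{equation}\label{eq:lct}
v(\Theta)\leq C\,\ell_S(v)\qquad\text{for all } v\in\Val.
\end{equation}
Indeed $\ell_{S'}\leq\ell_S$, and the log canonical threshold of $\Theta$ on $S'$ is positive.

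\subsection{Foliations}
A \emph{foliation} of rank $r\geq1$ on $X$ is a saturated coherent subsheaf $\F\subset T_X$ of rank $r$ which is closed under the Lie bracket. Its canonical sheaf is $\omega_\F=(\Lambda^r\F)^*$, with divisor class $K_\F$. We write $\omega_\F^{[i]}$ for the reflexive powers. The set $\Sing\F$ consists of the points where $X$ is singular or $\F$ is not a subbundle of $T_X$. It has codimension at least two.

We call $Z$ \emph{invariant} if $Z\not\subset\Sing\F$ and $\F$ is tangent to $Z$. In that case $\F$ induces a foliation $\F_Z$ of rank $r$ on $Z$, and a foliation $\F_S$ on every model $S$.

Let $\cH$ be a foliation on a normal projective variety $Z'$ with $K_\cH$ $\mq$-Cartier. For a resolution $\nu:S\to Z'$ write
$$K_{\cH_S}=\nu^*K_\cH+\sum_\Gamma a(\Gamma,\cH)\,\Gamma.$$
Following McQuillan \cite{McQ08}, $\cH$ has \emph{canonical singularities} if $K_\cH$ is $\mq$-Cartier and $a(\Gamma,\cH)\geq0$ for all $S$ and all $\Gamma$.

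Our auxiliary foliation need not have a $\mq$-Cartier canonical class, so we use the following notion.

\begin{defn}
Let $Z$ be invariant under $\F$. A \emph{majorant} of $\F$ is a $\mq$-line bundle $K$ on $X$ together with a homomorphism $\iota:\omega_\F^{[i]}\to iK$, for some $i\geq1$ with $iK$ a line bundle, which is nonzero at the general point of $Z$.
\end{defn}

If $K_\F$ is $\mq$-Cartier, it is a majorant with $\iota$ the identity.

\subsection{Orders of vanishing along the leaves}
Fix a foliation $\F$ of rank $r$ leaving $Z$ invariant, and a majorant $K$. A rational $r$-form $\alpha$ on $Z$ can be restricted to the leaves, and $\iota((\alpha|_\F)^i)$ is a rational section of $iK|_Z$. (It is rational by GAGA, because $\Omega^r_X\to\omega_\F$ and $\iota$ are homomorphisms of coherent sheaves.) For $v\in\Val$ put
$$v(\alpha)=\frac1i\,v\big(\iota((\alpha|_\F)^i)\big).$$
Then $v(f\alpha)=v(f)+v(\alpha)$ and $v(\alpha+\beta)\geq\min\{v(\alpha),v(\beta)\}$.

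\begin{defn}\label{def:R}
For a model $S$ and $v\in\Val$, let $R_S(v)$ be the minimum of $v(\alpha)$ over all $r$-forms $\alpha$ that are regular at the generic point of the center of $v$ on $S$. Let $d(v)=R_S(v)$, where $S$ is any model on which $v$ is a divisor.
\end{defn}

The image of $\Omega^r_S\to\omega_{\F_S}$ is $\cI_S\cdot\omega_{\F_S}$ for an ideal sheaf $\cI_S$. Since $\F_S$ is saturated, the zero set of $\cI_S$ has codimension at least two. Let $D_S=\sum d(\Gamma)\Gamma$, the sum being over the prime divisors of $S$. Then
\begin{equation}\label{eq:DS}
\mu^*K=K_{\F_S}+D_S,\qquad R_S(v)=v(D_S)+v(\cI_S).
\end{equation}

Suppose that $K=K_\F$ and that $Z\cap\Sing\F$ has codimension at least two in $Z$. Then $\F|_Z$ is a subbundle of $T_Z$ in codimension one, so $K_\F|_Z=K_{\F_Z}$. In this case
\begin{equation}\label{eq:d}
d(v)=-a(v,\F_Z).
\end{equation}

\subsection{An auxiliary foliation}

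\begin{lem}\label{lem:aux}
There is a foliation $\G$ of rank $n$ on $X$ which leaves $Z$ invariant and has a line bundle $B$ as a majorant. If $R^\G$ and $D^\G$ denote the associated objects, then for all models $\pi:S'\to S$,
$$R^\G_{S'}=\pi^*D_S^\G-K_{S'/S}.$$
\end{lem}
\begin{proof}
Let $q=\dim X-n$. Choose sections $g_0,\dots,g_q$ of a sufficiently ample line bundle $A_1$ such that $g_0|_Z\neq0$ and $g_1,\dots,g_q$ generate the ideal of $Z$ at its general point. Let $\G$ be the kernel of
$$T_X\to (2A_1)^{\oplus q},\qquad \xi\mapsto(g_0\,\xi g_j-g_j\,\xi g_0)_{1\leq j\leq q}.$$
It consists of the vector fields that annihilate the functions $g_j/g_0$, so it is saturated and closed under brackets. Near a general point of $Z$ these functions define a submersion with $Z$ as a fiber. Hence $\G$ has rank $n$ and $Z$ is invariant.

For $B$ sufficiently ample, $\omega_\G^*\otimes B$ has a section that does not vanish at the general point of $Z$. This section makes $B$ a majorant. On every model $\G_{S'}=T_{S'}$, so the ideal in \eqref{eq:DS} is trivial. The formula follows from \eqref{eq:DS} and $K_{S'}=\pi^*K_S+K_{S'/S}$.
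\end{proof}

\section{Extendable pairs}\label{sec:pairs}
We measure the sections that extend from $Z$ by their common zeros. In this section we show that a bound on the common zeros already gives the extension of a complete linear system.

\begin{defn}
Let $L$ be a $\mq$-line bundle on $X$ and $E:\Val\to\mq$ a function. The pair $(L,E)$ is \emph{extendable} if there is $m\geq1$ with the following property: $mL$ is a line bundle, and for every $v\in\Val$ some $f\in V(mL)$ satisfies $v(f)\leq mE(v)$. The pair is \emph{almost extendable} if $(L+A,E)$ is extendable for every ample $\mq$-line bundle $A$.
\end{defn}

The integer $m$ does not depend on $v$, and it may be replaced by any multiple. The following facts are immediate, the last one by multiplying sections.
\begin{itemize}
\item[(a)] If $A$ is ample and $E\geq0$, then $(A,E)$ is extendable and almost extendable.
\item[(b)] If $(L,E)$ is (almost) extendable and $E'\geq E$, then so is $(L,E')$.
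\item[(c)] A combination of (almost) extendable pairs with positive rational coefficients is (almost) extendable.
\end{itemize}

For an effective divisor $D$, let $s_D$ be the canonical section of $\cO(D)$.

\begin{lem}\label{lem:sat}
Let $(L,E)$ be extendable, where $E$ is a $\mq$-divisor on a model $\mu:S\to Z$. Then $E$ is effective, and there is a globally generated ample line bundle $A_0$ on $X$ such that
$$H^0(Z,A_0)\cdot s_{kE}\cdot H^0\big(S,k(\mu^*L-E)\big)\subset V(kL+A_0)$$
for all sufficiently divisible $k$.
\end{lem}
\begin{proof}
Take $m$ as in the definition, with $mE$ integral, and put $V=V(mL)$. Choose a model $\pi:S'\to S$ on which the base ideal of $V$ is $\cO_{S'}(-\Gamma)$ for an effective divisor $\Gamma$. Extendability says that $\Gamma\leq m\pi^*E$. In particular $E\geq0$.

The line bundle $M=\pi^*\mu^*(mL)-\Gamma$ is generated by $s_\Gamma^{-1}V$. It is therefore the pullback of $\cO(1)$ under a morphism to a projective space, and $\bigoplus_{j\geq0}H^0(S',jM)$ is a finitely generated module over $\operatorname{Sym}V$. Hence there is $j_0\geq1$ such that
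$$s_\Gamma^{\,j}H^0(S',jM)=V^{j-j_0}\cdot s_\Gamma^{\,j_0}H^0(S',j_0M)\subset V^{j-j_0}\cdot H^0(Z,j_0mL)$$
for all $j\geq j_0$. By \eqref{eq:serre}, choose a globally generated ample $A_0$ such that every section of $j_0mL+A_0$ on $Z$ extends. Then
$$H^0(Z,A_0)\cdot s_\Gamma^{\,j}H^0(S',jM)\subset V^{j-j_0}\cdot V(j_0mL+A_0)\subset V(jmL+A_0).$$
Finally, $\Gamma\leq m\pi^*E$ gives $s_{jmE}H^0(S,jm(\mu^*L-E))\subset s_\Gamma^{\,j}H^0(S',jM)$. Take $k=jm$.
\end{proof}

\section{Wronskians along the leaves}\label{sec:wr}
In this section we prove the inductive step. Throughout, $\F$ is a foliation of rank $r$ leaving $Z$ invariant, and $K$ is a majorant with homomorphism $\iota:\omega_\F^{[i]}\to iK$.

\subsection{Definition and basic properties}
For $N\geq1$ put
$$\rho=\binom{N+r}{r},\qquad w=\binom{N+r}{r+1}=\frac{N\rho}{r+1}.$$
Let $f_1,\dots,f_\rho$ be sections of a line bundle $\cL$. Near a point outside $\Sing\F$, choose a frame of $\cL$ and coordinates $(z_1,\dots,z_r,\zeta)$ in which the leaves are the sets $\zeta=\mathrm{const}$. Put
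$$W(f_1,\dots,f_\rho)=\det\big(\partial_z^\alpha f_j\big)_{|\alpha|\leq N,\ 1\leq j\leq\rho}\ (dz_1\wedge\dots\wedge dz_r)^{w}.$$

By the Leibniz rule, multiplying all the $f_j$ by a function $g$ changes the matrix by a triangular factor with $g$ on the diagonal. Thus
\begin{equation}\label{eq:homog}
W(gf_1,\dots,gf_\rho)=g^\rho\,W(f_1,\dots,f_\rho).
\end{equation}
A change of foliated coordinates changes the matrix by a block triangular factor. Its diagonal blocks are the symmetric powers $S^0,\dots,S^N$ of the Jacobian matrix along the leaves. The determinant of the $j$-th block is the Jacobian determinant to the power $\binom{j+r-1}{r}$, and these exponents add up to $w$. So $W$ is a well-defined section of $\rho\cL+wK_\F$ outside $\Sing\F$.

Since $X$ is normal and $\Sing\F$ has codimension at least two, $\iota^w(W^i)$ extends to a section of $i(\rho\cL+wK)$ on $X$. Near its general point, $Z$ is a union of local leaves. The restriction of $W$ to $Z$ is therefore the Wronskian of the sections $f_j|_Z$ along $\F_Z$.

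\subsection{The inductive step}

\begin{prop}\label{prop:step}
Let $\mu:S\to Z$ be a model, $G$ a very ample divisor on $S$, and $\tau>0$ a rational number. Let $(L,E)$ be almost extendable, where $E$ is a $\mq$-divisor on $S$ such that $\mu^*L-E-\tau G$ is ample. Then
$$\Big(L+\frac{\tau}{r+1}K,\ E+\frac{\tau}{r+1}R_S\Big)$$
is almost extendable.
\end{prop}
\begin{proof}
Let $A$ be an ample $\mq$-line bundle and put $L'=L+A/2$. Then $(L',E)$ is extendable. Let $A_0$ be given by Lemma \ref{lem:sat} for this pair. Choose $k$ so divisible that the conclusion of that lemma holds, $N=k\tau$ is an integer, $k(\mu^*L'-E)-NG$ is globally generated, and $A/2-A_0/k$ is ample. These choices do not involve any valuation.

Now fix $v\in\Val$, and a point $x$ in its center on $S$. Choose sections $\gamma_0,\dots,\gamma_n$ of $G$ such that $\gamma_0(x)\neq0$ and the functions $x_j=\gamma_j/\gamma_0$ are coordinates near $x$. The wedge products of $r$ of the forms $dx_j$ generate $\Omega_S^r$ near $x$. After renumbering, we may assume that
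$$v(dx_1\wedge\dots\wedge dx_r)=R_S(v).$$
In particular $x_1,\dots,x_r$ are local coordinates on a general leaf. Consider the $\rho$ sections
$$g_\alpha=\gamma_0^N\,x_1^{\alpha_1}\cdots x_r^{\alpha_r}\in H^0(S,NG),\qquad|\alpha|\leq N.$$
Computing in these coordinates, and using \eqref{eq:homog}, we find
$$W\big((g_\alpha)_\alpha\big)=C\,\gamma_0^{N\rho}\,(dx_1\wedge\dots\wedge dx_r)^w|_\F,\qquad C=\pm\prod_\alpha\alpha!\neq0.$$

Choose $a\in H^0(Z,A_0)$ and $h\in H^0(S,k(\mu^*L'-E)-NG)$ with $v(a)=v(h)=0$. By Lemma \ref{lem:sat}, each section $a\,s_{kE}\,h\,g_\alpha$ is the restriction of a section $f_\alpha$ of $kL'+A_0$ on $X$. Their Wronskian gives a section $\Phi=\iota^w(W((f_\alpha)_\alpha)^i)$ of
$$i\big(\rho(kL'+A_0)+wK\big)=i\rho k\Big(L'+\frac{A_0}{k}+\frac{\tau}{r+1}K\Big).$$
By \eqref{eq:homog}, its restriction to $Z$ satisfies
$$v(\Phi|_Z)=i\big(\rho k\,v(E)+w\,R_S(v)\big)=i\rho k\Big(v(E)+\frac{\tau}{r+1}R_S(v)\Big).$$
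The integer $i\rho k$ is independent of $v$. Hence
$$\Big(L'+\frac{A_0}{k}+\frac{\tau}{r+1}K,\ E+\frac{\tau}{r+1}R_S\Big)$$
is extendable. Adding the extendable pair $(A/2-A_0/k,0)$ completes the proof.
\end{proof}

\section{Iterated Nash blow-ups}\label{sec:nash}
Proposition \ref{prop:step} loses the function $R_S$, while the definition of canonical singularities only controls $d$. In this section we compare the two.

\begin{lem}\label{lem:compare}
Let $\F$ be a foliation leaving $Z$ invariant, with a majorant. For models $\pi:S'\to S$ we have
$$R_{S'}\leq R_S\leq R_{S'}+K_{S'/S}.$$
\end{lem}
\begin{proof}
The first inequality follows from $\pi^*\Omega_S^r\subset\Omega^r_{S'}$. For the second, let $M$ be the Jacobian matrix of $\pi$ in local coordinates. By the Laplace expansion, $(\det M)(\Lambda^rM)^{-1}$ has regular entries; up to sign they are the complementary minors of $M$. Hence $(\det M)\,\Omega^r_{S'}\subset\pi^*\Omega_S^r$. Since $\det M$ is a local equation of $K_{S'/S}$, the inequality follows.
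\end{proof}

From now on we fix foliations $\F_1,\dots,\F_l$ leaving $Z$ invariant, with ranks $r_j$ and majorants $K_j$. We also fix positive rational numbers $c_1,\dots,c_l$. If $d_j$ and $R_{j,S}$ are the functions of Definition \ref{def:R} for $\F_j$, we put
\begin{equation}\label{eq:sum}
K=\sum c_jK_j,\qquad d=\sum c_jd_j,\qquad R_S=\sum c_jR_{j,S},\qquad c=\sum c_j.
\end{equation}

\begin{lem}\label{lem:nash}
Let $F$ be a $\mq$-divisor on a model $S$ such that $v(F)\geq d(v)$ for all $v\in\Val$. Then for every integer $J\geq1$ there is a model $S'\to S$ such that
$$R_{S'}\leq F+\frac{c}{J}\,K_{S'/S}\qquad\text{on }\Val.$$
\end{lem}
\begin{proof}
Put $S_0=S$. Given $S_k$, let $S_{k+1}\to S_k$ be a model on which the ideals $\cI_{S_k}$ of all the foliations $\F_j$ become invertible. By \eqref{eq:DS}, the function $R_{S_k}$ is then a $\mq$-divisor on $S_{k+1}$.

If $v$ is a prime divisor of $S_{k+1}$, then $R_{S_{k+1}}(v)=d(v)$. Lemma \ref{lem:compare} gives
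$$R_{S_k}(v)\leq d(v)+c\,v(K_{S_{k+1}/S_k})\leq v(F)+c\,v(K_{S_{k+1}/S_k}).$$
This is an inequality between the coefficients of two $\mq$-divisors on $S_{k+1}$. It therefore holds for all $v\in\Val$. Sum it over $0\leq k<J$ and use $R_{S_J}\leq R_{S_k}$. We obtain
$$J\,R_{S_J}\leq\sum_{k=0}^{J-1}R_{S_k}\leq J\,F+c\,K_{S_J/S_0}.$$
Take $S'=S_J$.
\end{proof}

\section{Extension from invariant subvarieties}\label{sec:ext}
We now prove the main theorem, in the setting of \S\ref{subsec:setting} and with the notation \eqref{eq:sum}.

\begin{thm}\label{thm:main}
Let $A$ be an ample $\mq$-line bundle on $X$ and put $L=A+K$. Let $\mu:S\to Z$ be a model and $F$ a $\mq$-divisor on $S$. Assume that $v(F)\geq d(v)$ for all $v\in\Val$, and that $P=\mu^*L-F$ is ample. Then for every rational $\epsilon>0$:
\begin{itemize}
\item[(1)] the pair $(L,\,F+\epsilon\,\ell_S)$ is extendable;
\item[(2)] $\dim V(kL)\geq(P^n-\epsilon)\,k^n/n!$ for all sufficiently divisible $k$.
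\end{itemize}
\end{thm}
\begin{proof}
We divide the proof into three steps.

\subsubsection*{Step 1}
We choose the model on which the induction takes place. Let $\G$ and $B$ be as in Lemma \ref{lem:aux}, and let $D$ be an effective divisor on $S$ with $D\geq D_S^\G$. Let $J$ be a large integer, and put
$$\delta=\frac cJ,\qquad A'=(1-\delta)A-\delta B,\qquad P'=P-\delta\mu^*A-\delta D.$$
We take $J$ so large that $A'$ and $P'$ are ample, $(P')^n>P^n-\epsilon$, and $\delta D\leq\frac\epsilon2\ell_S$. The last condition can be met by \eqref{eq:lct}.

Let $\pi:S'\to S$ be given by Lemma \ref{lem:nash}, and put $\mu'=\mu\circ\pi$. Lemmas \ref{lem:nash} and \ref{lem:aux} give the key inequality
\begin{equation}\label{eq:key}
R_{S'}+\delta R^\G_{S'}\leq\big(F+\delta K_{S'/S}\big)+\delta\big(D-K_{S'/S}\big)=F+\delta D.
\end{equation}

Since $\mu'^*A$ is big, there is an effective $\mq$-divisor $\Theta$ on $S'$ such that $\mu'^*A-\Theta$ is ample. For a small rational $\eta>0$, the classes
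\begin{align*}
P_0&=\mu'^*A'-\eta\Theta=\mu'^*(A'-\eta A)+\eta(\mu'^*A-\Theta),\\
P_1&=\pi^*P'-\eta\Theta=\pi^*(P'-\eta\mu^*A)+\eta(\mu'^*A-\Theta)
\end{align*}
are ample, each being the sum of a nef class and an ample class. We take $\eta$ so small that also $P_1^n>P^n-\epsilon$ and $\eta\Theta\leq\frac\epsilon2\ell_S$.

\subsubsection*{Step 2}
For rational $s\in[0,1]$ put
$$L_s=A'+s(K+\delta B),\qquad E_s=\eta\Theta+s\,\pi^*(F+\delta D).$$
Then $L_1=L-\delta A$ and $\mu'^*L_s-E_s=(1-s)P_0+sP_1$. We show that $(L_1,E_1)$ is almost extendable.

Fix a very ample divisor $G$ on $S'$, and put
$$\kappa=\sum_jc_j(r_j+1)+\delta(n+1).$$
Choose an integer $Q$ so large that $P_0-\tau G$ and $P_1-\tau G$ are ample, where $\tau=\kappa/Q$. Then $\mu'^*L_s-E_s-\tau G$ is ample for all $s\in[0,1]$.

The pair $(L_0,E_0)=(A',\eta\Theta)$ is almost extendable by (a). Suppose that $(L_s,E_s)$ is almost extendable, with $s\leq1-1/Q$. Apply Proposition \ref{prop:step} on $S'$ to each $\F_j$ and to $\G$. The pairs
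$$\Big(L_s+\frac{\tau K_j}{r_j+1},\ E_s+\frac{\tau R_{j,S'}}{r_j+1}\Big)\quad\text{and}\quad\Big(L_s+\frac{\tau B}{n+1},\ E_s+\frac{\tau R^\G_{S'}}{n+1}\Big)$$
are almost extendable. Form their convex combination with the coefficients $c_j(r_j+1)/\kappa$ and $\delta(n+1)/\kappa$. By (c), the pair
$$\Big(L_s+\frac1Q(K+\delta B),\ E_s+\frac1Q\big(R_{S'}+\delta R^\G_{S'}\big)\Big)$$
is almost extendable. By \eqref{eq:key} and (b), so is $(L_{s+1/Q},E_{s+1/Q})$. After $Q$ steps we reach $(L_1,E_1)$.

\subsubsection*{Step 3}
By Step 2, the pairs $(L,E_1)$ and $(L-\frac\delta2A,E_1)$ are extendable. Since $E_1\leq F+\epsilon\,\ell_S$, assertion (1) follows.

Apply Lemma \ref{lem:sat} to the second pair. For sufficiently divisible $k$ it gives
$$\dim V\big(kL-\tfrac{k\delta}{2}A+A_0\big)\geq h^0\big(S',k(P_1+\tfrac\delta2\mu'^*A)\big).$$
For such $k$ we may also assume that $\frac{k\delta}2A-A_0$ has a section which is not identically zero on $Z$. Multiplying by it, we see that the left side is at most $\dim V(kL)$. The class $P_1+\frac\delta2\mu'^*A$ is ample, and its top self-intersection is at least $P_1^n>P^n-\epsilon$. Assertion (2) follows from asymptotic Riemann--Roch.
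\end{proof}

We combine this with Fujita's approximation theorem \cite[Theorem 11.4.4]{Laz04}. It says that a big $\mq$-divisor $M$ on a projective variety pulls back, on a suitable resolution, to $P+F_1$, where $P$ is ample, $F_1$ is effective, and $P^n$ is as close to $\vol(M)$ as we wish.

\begin{cor}\label{cor:vol}
Suppose that $K_j=K_{\F_j}$ for all $j$. Let $Z'$ be a normal projective variety birational to $Z$. Assume that the foliations $\cH_j$ induced by the $\F_j$ on $Z'$ have $\mq$-Cartier canonical classes, and that $\sum c_j\,a(v,\cH_j)\geq0$ for all $v\in\Val$. Let $\mu:S\to Z$ be a model with a birational morphism $\nu:S\to Z'$, let $A$ be an ample $\mq$-line bundle on $X$, and put
$$M=\mu^*A+\nu^*\sum c_jK_{\cH_j}.$$
Then for every $\epsilon>0$ and all sufficiently divisible $k$,
$$\dim V\big(k(A+K)\big)\geq\big(\vol(M)-\epsilon\big)\frac{k^n}{n!}.$$
\end{cor}
\begin{proof}
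We may assume that $M$ is big. After passing to a higher model, $M=P+F_1$ with $P$ ample, $F_1\geq0$ and $P^n>\vol(M)-\epsilon/2$. By \eqref{eq:DS}, we have $\mu^*(A+K)=M+F_0$, where $F_0$ is the $\mq$-divisor on $S$ whose coefficient along a prime divisor $v$ is $d(v)+\sum c_j\,a(v,\cH_j)$. The same formula holds on every higher model. Hence $v(F_0)\geq d(v)$ for all $v\in\Val$. Apply Theorem \ref{thm:main}(2) with $F=F_0+F_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intr:ext}]
Apply Corollary \ref{cor:vol} with $Y$ a point, $l=1$, $c_1=1$ and $Z'=Z$. This gives the inequality. If $K_\F|_Z=K_{\F_Z}$, the opposite inequality is trivial.
\end{proof}

\section{Deformation invariance}\label{sec:def}
We pass from extension to invariance by two standard facts. Let $p:X\to Y$ be proper and $\cL$ a line bundle on $X$.

First, suppose that sections $f_1,\dots,f_N$ of $\cL$ near $X_0$ are linearly independent on the set of points of $X_0$ where $X$ is smooth and $p$ is a submersion. Then they are linearly independent on $X_t$ for all $t$ near $0$. Indeed, choose such points $x_1,\dots,x_N$ with $\det(f_i(x_j))\neq0$, and move them along local sections of $p$.

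Second, let $U$ be a connected open set over which $p$ is flat. By Grauert's semicontinuity theorem, $h^0(X_t,\cL)$ attains its minimum over $U$ exactly on the complement of a proper analytic subset. So if $h^0(X_t,\cL)\geq N$ on a nonempty open subset of $U$, the same holds on all of $U$.

\subsection{For flat families}

\begin{proof}[Proof of Theorem \ref{thm-intr:inv}]
Suppose first that $A$ is $p$-ample, and put $L=K_\F+A$. The fiber $Z=X_0$ is normal and invariant, and $K_\F|_Z=K_{\F_0}$. By Corollary \ref{cor:vol} with $Z'=Z$ and the two facts above,
$$h^0(X_t,kL)\geq\dim V(kL)\geq\big(\vol(L|_{X_0})-\epsilon\big)\frac{k^n}{n!}$$
for all $t\in Y$ and all sufficiently divisible $k$. Hence $\vol(L|_{X_t})\geq\vol(L|_{X_0})$. For $A=0$, apply this to $K_\F+\sigma A_1$ with $A_1$ $p$-ample, let $\sigma\to0$, and use the continuity of the volume.

For very general $t$, semicontinuity gives $h^0(X_t,kL)\leq h^0(X_0,kL)$ for all $k$ such that $kL$ is a line bundle. So the volumes are equal. If $\F_t$ has canonical singularities, we exchange the roles of $0$ and $t$.
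\end{proof}

Since Corollary \ref{cor:vol} holds for weighted sums, this also proves Remark \ref{rem:weights}.

\subsection{For smooth families}
We use the following qualitative form of the Ohsawa--Takegoshi theorem; see \cite{Cao17,ZZ18} and \cite[Theorem 1.3]{DWZZ}.

\begin{thm}\label{thm:OT}
Let $X$ be a weakly pseudoconvex K\"ahler manifold, and let $p:X\to\mc^q$ be a bounded holomorphic map for which $0$ is a regular value with compact fiber $X_0$. Let $L$ be a line bundle on $X$ with a singular metric of semipositive curvature. Then every holomorphic section of $K_X+L$ on $X_0$ which is square integrable for this metric extends holomorphically to $X$.
\end{thm}

Recall that $\kappa_\sigma(D)$ is the largest integer $k$ such that $\limsup_m m^{-k}h^0(mD+H)>0$ for some ample line bundle $H$. It is $-\infty$ if there is no such $k\geq 0$ \cite{Nak04}.

\begin{proof}[Proof of Theorem \ref{thm-intr:twist}]
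We may assume that $u\neq0$. Put $Z=S=X_0$, $L=2A+mK_\F$ and $F=\operatorname{div}(u)$. By \eqref{eq:d} we have $d\leq0\leq F$, and $L|_{X_0}-F\sim A|_{X_0}$ is ample. Apply Theorem \ref{thm:main}(1) with $c_1=m$ and $\epsilon=1/2$. We obtain an integer $k$ and finitely many sections $f_j$ of $kL$ near $X_0$ such that
$$\frac1k\min_j v(f_j|_{X_0})\leq v(u)+\frac12\ell_S(v)\qquad\text{for all } v\in\Val.$$

The metric $(\sum|f_j|^2)^{-1/k}$ on $L$ has semipositive curvature. We claim that $|u|^2(\sum|f_j|^2)^{-1/k}$ is locally integrable on $X_0$. Pass to a log resolution of $u$ and of the ideal generated by the $f_j|_{X_0}$. Along a prime divisor $v$ with local equation $z$, the integrand times the Jacobian factor behaves like $|z|^{2e}$, where
$$e=v(u)-\frac1k\min_jv(f_j|_{X_0})+\ell_S(v)-1\geq\frac12\ell_S(v)-1>-1.$$
This proves the claim. So $uh$ is a square integrable section of $K_{X_0}+L$. Theorem \ref{thm:OT}, applied over a small ball around $0$, extends it.

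Now choose $A$ so ample that $A$ and $K_{X_0}+A$ have nonzero sections on $X_0$. Fixing $h\neq0$ and using the two facts above, we get
\begin{equation}\label{eq:twist}
h^0(X_0,mK_{\F_0}+A)\leq h^0(X_t,mK_{\F_t}+K_{X_t}+2A)
\end{equation}
for all $m\geq 1$ and all $t\in Y$. Since $A$ can be taken arbitrarily ample, $\kappa_\sigma(K_{\F_0})\leq\kappa_\sigma(K_{\F_t})$.

Let $H$ be a smooth ample divisor on $X_t$ such that $H-K_{X_t}-2A$ is linearly equivalent to an effective divisor. Then \eqref{eq:twist} gives
$$h^0(X_0,mK_{\F_0})\leq h^0(X_t,mK_{\F_t})+h^0(H,mK_{\F_t}+H),$$
and the last term is $O(m^{n-1})$. If $\F_t$ has canonical singularities, exchanging $0$ and $t$ gives the opposite inequalities.
\end{proof}

\subsection{For degenerations}

\begin{thm}\label{thm:degen}
Let $X$ be a complex manifold and $p:X\to\Delta$ a projective surjective morphism onto the disc, which is a submersion with connected fibers over $\Delta\setminus\{0\}$. Assume that $X$ carries a $p$-ample line bundle $A$. Let $\F$ be a foliation on $X$ tangent to the fibers. Let $Z_1,\dots,Z_b$ be distinct normal components of $X_0$ of multiplicity one. Suppose that $\F_{Z_j}$ is birational to a foliation $\cH_j$ with canonical singularities on a normal projective variety. Then
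$$\sum_{j=1}^b\vol(K_{\cH_j})\leq\vol(K_\F|_{X_t})\qquad\text{for all } t\neq0.$$
\end{thm}
\begin{proof}
Each $Z_j$ is a divisor, so it is not contained in $\Sing\F$. The map $p$ is a submersion at its general point, so $Z_j$ is invariant. Put $L=K_\F+\epsilon A$ with $\epsilon>0$ rational. By Corollary \ref{cor:vol}, for sufficiently divisible $k$, the sections of $kL$ near $X_0$ span on $Z_j$ a space of dimension at least $(\vol(K_{\cH_j})-\epsilon)k^n/n!$, where $n=\dim X_t$.

Choose an integer $a$ and sections $e_1,\dots,e_b$ of $aA$ near $X_0$ such that $e_j$ vanishes on $Z_i$ for $i\neq j$, but not on $Z_j$. Multiply the sections found for $Z_j$ by $e_j$. Together they span on $\bigcup Z_j$ a space whose dimension is at least the sum of the dimensions above. The two facts at the start of this section give
$$h^0(X_t,kL+aA)\geq\sum_j\big(\vol(K_{\cH_j})-\epsilon\big)\frac{k^n}{n!}\qquad\text{for all } t\neq0.$$
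Let $k\to\infty$, and then $\epsilon\to0$.
\end{proof}

\section{Positivity of direct images of foliated pluricanonical bundles}\label{sec:direct}
In this section we apply the extension theorem on a compact total space, with a fiber as the invariant subvariety.

\begin{proof}[Proof of Theorem \ref{thm-intr:direct}]
Let $n=\dim X_y$ and $v_0=\vol(K_{\F_y})>0$. Over a Zariski open neighborhood of $y$ we have a family of foliations. By Theorem \ref{thm-intr:inv}, $K_\F$ is big on its fibers. Hence $K_\F+b\,p^*H$ is big for some integer $b>0$, and we can write
$$K_\F+b\,p^*H\sim_\mq A+D$$
with $A$ ample on $X$ and $D$ effective. For rational $\sigma$ with $0<\sigma<1/b$ we have
$$K_\F+p^*H\sim_\mq L_\sigma+\sigma D,\qquad L_\sigma=(1-\sigma)K_\F+\big(\sigma A+(1-\sigma b)p^*H\big).$$
The class in the last bracket is ample on $X$.

Apply Corollary \ref{cor:vol} to the projective variety $X$ over a point, with $Z=Z'=X_y$ and $c_1=1-\sigma$. For sufficiently divisible $m$, the global sections of $mL_\sigma$ span on $X_y$ a space of dimension at least
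$$N_m=\big((1-\sigma)^nv_0-\sigma\big)\frac{m^n}{n!}.$$
Sections that are linearly independent on $X_y$ remain so on all nearby fibers, and a general one of these fibers is not contained in the support of $D$. Multiplying by $s_{m\sigma D}$, we obtain at least $N_m$ global sections of $p_*(mK_\F)\otimes\cO_Y(mH)$ which are linearly independent at a general point of $Y$.

On the other hand, for large $m$,
$$\rk p_*(mK_\F)\leq h^0(X_y,mK_{\F_y})\leq(v_0+\sigma)\frac{m^n}{n!}.$$
The ratio of the two bounds tends to $1$ as $\sigma\to0$, and the theorem follows.
\end{proof}

\end{document}
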